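\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\ddc}{dd^c}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\sfl}{\mathrm{sf}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator*{\mean}{mean}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Complete hyperk\"ahler metrics on algebraic integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when an algebraic integrable system $\pi\colon M\to\C^k$ carries a complete hyperk\"ahler metric on which regular functions grow like $e^{o(r^2)}$. This happens, in one polarization or equivalently in all of them, exactly when the special K\"ahler form of the base dominates the complex Hessian of a function of superlogarithmic growth. No symmetry or asymptotic model is assumed, and there is no restriction on the types of singular fibres. The condition holds for smooth systems of spectral curves on rational Poisson surfaces.
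\end{abstract}

\maketitle

\section{Introduction}

The moduli space of stable Higgs bundles of coprime rank and degree carries two structures of rather different natures. The first is algebraic: a symplectic form, and a proper map to a vector space with Lagrangian fibres. The second is a complete hyperk\"ahler metric, obtained by solving Hitchin's equations \cite{Hi1}. Many other varieties share the first structure. Seiberg and Witten \cite{SW} argued that those arising from supersymmetric gauge theories should also have the second, with fibres of any prescribed volume. Gaiotto, Moore and Neitzke \cite{GMN} proposed a construction when the fibres are small. It starts from the semiflat metric \cite{Fre}, which lives on the union of the smooth fibres, and corrects it by means of wall-crossing data.

For Higgs bundles, where existence is not in question, the analytic study of this picture was begun by Mazzeo, Swoboda, Wei\ss\ and Witt \cite{MSWW1}. The Hitchin metric is now known to approach the semiflat metric along rays in the regular locus \cite{MSWW2,Fr,Mo}. Much less is known about existence. In complex dimension two, Hein \cite{He} constructed complete metrics on the complement of a fibre in a rational elliptic surface, building on the method of Tian and Yau \cite{TY}. Liang and Zhang \cite{LZ} extended this to certain Calabi--Yau threefolds fibred over a curve. In higher dimensions, hyperk\"ahler metrics have been obtained for particular families from gauge theory, notably for wild Higgs bundles \cite{BB} and periodic monopoles \cite{CK,Fo}; see \cite{CW} for the doubly periodic case.

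A general construction meets two difficulties once the base has dimension at least two. The singular fibres extend to infinity, and there is no list of local models which could be glued in along them. Moreover, a Ricci-flat K\"ahler metric on a noncompact symplectic variety need not make the symplectic form parallel. In this paper we overcome both difficulties and obtain a necessary and sufficient condition for existence.

By an \emph{integrable system} we mean a smooth quasi-projective variety $M$ of dimension $n=2k$, an algebraic symplectic form $\Omega$, and a proper surjective morphism $\pi\colon M\to\C^k$ with connected $k$-dimensional Lagrangian fibres. A \emph{polarization} is a class $\kappa\in H^2(M,\R)$ which is the restriction of a K\"ahler class on a smooth projective compactification. These data determine the \emph{special K\"ahler current} $\beta$ on $\C^k$, see \eqref{beta}.

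A K\"ahler form $\omega$ is \emph{compatible} with $\Omega$ if $(\omega,2\operatorname{Re}\Omega,2\operatorname{Im}\Omega)$ is a hyperk\"ahler triple. A complete metric has \emph{moderate growth} if $\log(1+|\pi|^2)=o(r^2)$, where $r$ is the distance from a fixed point. Equivalently, every regular function on $M$ grows at most like $e^{o(r^2)}$.

\begin{theorem}[Existence criterion]\label{main}
For a polarized integrable system the following are equivalent.
\begin{enumerate}
\item[(i)] The class $\kappa$ contains a complete K\"ahler form $\omega$ of moderate growth which is compatible with $\Omega$.
\item[(ii)] There is a continuous function $G$ on $\C^k$ with
\[
\ddc G\le\beta\qquad\text{and}\qquad \lim_{|b|\to\infty}\frac{G(b)}{\log|b|}=+\infty .
\]
\end{enumerate}
Condition \textup{(ii)} is independent of $\kappa$. When it holds, $\omega$ can be chosen asymptotic to a semiflat metric $\omega_\sfl$, in the sense that for every $y\in M$
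\begin{equation}\label{asym}
\lim_{r\to\infty}\ \mean_{B(y,r)}\ (\tr_\omega\omega_\sfl-n)=0 .
\end{equation}
\end{theorem}

The two metrics in \eqref{asym} have the same volume form, so the integrand is nonnegative and vanishes only where they agree.

For $\mathrm{SL}(2,\C)$-Higgs bundles, a multiple of the $L^1$ norm of the quadratic differential is a potential for $\beta$ \cite{Hi2}, so (ii) holds. It fails for the preimage of $\C^k$ in a compact Lagrangian fibration over $\PP^k$, where $\beta$ has finite mass. Our main application is to systems which in general have no scaling symmetry, even asymptotically.

\begin{theorem}[Systems of spectral curves]\label{spectral}
Let $S$ be a smooth projective rational surface, $Y$ a connected effective anticanonical divisor, and $\Sigma\subset S\setminus Y$ a smooth connected projective curve of genus $k\ge1$. Fix an ample class on $S$ and an Euler characteristic. Consider the moduli space of semistable one-dimensional sheaves whose Fitting support is a member of $|\Sigma|$ disjoint from $Y$, and let $M$ be the component containing the line bundles on smooth curves. If all sheaves in $M$ are stable, then every polarization of $M$ contains a complete hyperk\"ahler metric compatible with Mukai's symplectic form.
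\end{theorem}

Curves with a prescribed intersection with $Y$ are brought into this form by blowing up. Toric surfaces give in this way the compactified cluster integrable systems of \cite{GK}, and the curves $w+w^{-1}=x^{k+1}+b_1x^{k-1}+\dots+b_k$ give the periodic Toda chain. For $k=1$ we recover Hein's existence statement for all types of the removed fibre, though not his finer asymptotics.

We now describe the proof. The semiflat metric plays the part which the limiting configurations play in \cite{MSWW1}, but we do not desingularize it by gluing. We use it only as a barrier for a twisted K\"ahler--Einstein equation with a small negative constant. This produces complete metrics which are almost compatible with $\Omega$ on large sets, but whose potentials are poorly controlled. The central observation is that for any such metric the fibre integral of $\omega^{k+1}$ is close to a fixed multiple of $\beta$. This lets us discard the uncontrolled part of the potential, and the rest is estimated with the heat kernel of the unknown metric.

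Several ingredients have earlier sources. Semiflat potentials are used in maximum principles in \cite{ST}. Uniform Skoda inequalities on the fibres, and the control of distance functions by the mass of the K\"ahler form, appear in Y.~Li's work on collapsing Calabi--Yau metrics, see \cite{YL}. The passage from plurisubharmonic functions to holomorphic sections in Lemma~\ref{skoda} follows \cite{DK}, and the quaternionic Hessian in \S\ref{converse} is that of \cite{AV}.

We do not know whether moderate growth follows from completeness, and we make no claim about the correction terms predicted in \cite{GMN}.

\section{Preliminaries on integrable systems}

\subsection{Conventions}
We write $\ddc=i\partial\bar\partial$ and $\Delta=\tr_\omega\ddc$, abbreviate plurisubharmonic to psh, and identify functions and forms on $\C^k$ with their pullbacks. In maximum principles we use that if $u$ is psh, $v$ is smooth and $u-v$ has a local maximum at $x$, then $\ddc v\ge0$ at $x$.

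For any K\"ahler form $\omega$ there is at each point a coframe with
\[
\omega=i\sum_{j=1}^ne_j\wedge\bar e_j,\qquad \Omega=\sum_{j=1}^k\sigma_j\,e_j\wedge e_{k+j},\qquad\sigma_j>0.
\]
Setting $\mu=\Omega^k\wedge\bar\Omega^k/(k!)^2$, we have
\begin{equation}\label{sigma}
|\Omega|^2_\omega=\sum\sigma_j^2,\qquad \mu=\Big(\prod\sigma_j^2\Big)\frac{\omega^n}{n!}.
\end{equation}
By \cite[Lemma 6.8]{Hi1}, $\omega$ is compatible with $\Omega$ if and only if all $\sigma_j\equiv1$.

After blowing up at infinity, we have a smooth compactification $X$ to which $\pi$ extends as a morphism to $\PP^k$, and a K\"ahler form $\omega_0$ on $X$ representing $\kappa$ on $M$. Embed $X$ in a projective space so that $\omega_0\le\omega_\FS$. Coordinate balls refer to a fixed finite atlas of $X$.

Fix a nonzero polynomial $s$ vanishing at the critical values of $\pi$, and put $B^\circ=\{s\ne0\}$ and $M^\circ=\pi^{-1}(B^\circ)$. Define
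\[
T=1+\log(1+|b|^2),\qquad L=NT-\log|s|^2,
\]
with an integer $N\ge\deg s$ so large that $L\ge T$. Note that $e^{-L}$ is smooth on $X$.

A semialgebraic function which is bounded over compact subsets of $\C^k$, respectively of $B^\circ$, is at most $e^{CT}$, respectively $e^{CL}$ \cite[\S2.6]{BCR}. We refer to such estimates as \emph{algebraic bounds}. For example,
\begin{equation}\label{alg}
e^{-CT}\omega_0^n\le\mu\le e^{CT}\omega_0^n,\qquad|\Omega|_{\omega_0}\le e^{CT}.
\end{equation}
Fix $\alpha>0$ with $\int_Xe^{2\alpha L}\omega_0^n<\infty$. By Jensen's inequality,
\begin{equation}\label{meanL}
\mean_Q L\le C(1+|\log\varrho|)\quad\text{for every coordinate ball $Q$ of radius $\varrho$.}
\end{equation}

\subsection{The special K\"ahler current}\label{sk}
For $b\in B^\circ$ the fibre $M_b$ is a complex torus. Let $\omega_b$ be its flat K\"ahler form in the class $\kappa$, let $V=\int_{M_b}\omega_0^k$, and let $m_b=\omega_b^k/V$ be its Haar measure. The measure $\mu$ disintegrates into the $m_b$, so the density of $m_b$ with respect to $\omega_0^k$ lies between $e^{-CL}$ and $e^{CL}$. Define the closed positive $(1,1)$-current
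\begin{equation}\label{beta}
\beta=\frac kV\,\pi_*\big(\Omega\wedge\bar\Omega\wedge\omega_0^{k-1}\big).
\end{equation}
Contracting $\Omega$ with any lift of $v\in T_bB^\circ$ gives a holomorphic $1$-form $a_v$ on $M_b$, and
\begin{equation}\label{hodge}
|v|_\beta^2=\frac kV\int_{M_b}ia_v\wedge\bar a_v\wedge\omega_0^{k-1}=|a_v|^2_{\omega_b}.
\end{equation}
The relative eigenvalues of the flat forms of two polarizations are determined by intersection numbers on $M_b$, so they do not depend on $b$. Thus a change of $\kappa$ changes $\beta$ by a bounded factor.

Dually, if $\xi_j$ is the Hamiltonian vector field of the coordinate $b_j$, then
\begin{equation}\label{cometric}
|db_j|^2_\beta=|\xi_j|^2_{\omega_b}=\int_{M_b}|\xi_j|^2_{\omega_0}\,dm_b\le e^{CT}.
\end{equation}

For a K\"ahler form $\omega$ in the class $\kappa$, defined over an open subset of $\C^k$, put
\[
\beta_\omega=\frac{\pi_*\omega^{k+1}}{(k+1)V}.
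\]

\begin{lemma}\label{fibre}
If $c^{-1}\le\sigma_j^2\le c$ along a smooth fibre $M_b$, then $c^{-1}\beta\le\beta_\omega\le c\beta$ at $b$.
\end{lemma}

\begin{proof}
Let $v^\perp$ be the lift of $v$ which is orthogonal to the fibre. Then $|v|^2_{\beta_\omega}=V^{-1}\int_{M_b}|v^\perp|^2_\omega\,\omega^k$. The map $\Omega\colon TM\to T^*M$ has singular values $\sigma_j$ and sends $TM_b$ onto its annihilator. The induced map $TM/TM_b\to T^*M_b$ and its inverse therefore have norm at most $\sqrt c$. So $|v^\perp|^2_\omega$ and $|a_v|^2_\omega$ agree up to a factor $c$. Finally,
\[
\int_{M_b}|a_v|^2_\omega\,\omega^k=k\int_{M_b}ia_v\wedge\bar a_v\wedge\omega^{k-1}=V|v|_\beta^2,
\]
because $a_v$ is closed.
\end{proof}

We make one normalization. The current $\tau=V^{-1}\pi_*(\Omega\wedge\omega_0^k)$ is closed and of type $(2,0)$, so it is a holomorphic form, and it is polynomial by \eqref{alg}. Write $\tau=d\vartheta$ with $\vartheta$ holomorphic. The vector field $\xi$ with $\iota_\xi\Omega=-\vartheta$ is tangent to the fibres, hence complete, and its time-one map pulls $\Omega$ back to $\Omega-\tau$. This map preserves $\pi$ and $\kappa$, and replacing $\Omega$ by $\Omega-\tau$ changes neither $\beta$ nor $\mu$. \emph{We may therefore assume that $\tau=0$.}

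\subsection{Results from analysis}
We shall use the following known theorems.

\medskip\noindent{\bf Theorem A} (Yau \cite{Ya}, Ko\l odziej \cite{Ko}, Di Nezza--Guedj--Guenancia \cite[Theorem A]{DGG}). {\em Let $(Z,\theta)$ be a compact K\"ahler manifold of dimension $m$, and let $\nu$ be a smooth positive probability measure. There is a K\"ahler form $\theta+\ddc\psi$ whose normalized volume form is $\nu$, and $\osc\psi$ is bounded in terms of $(Z,\theta)$ and the $L^2$ norm of the density of $\nu$. If $0<a\le1$ and $\int e^{a(\sup u-u)}d\nu\le A$ for all $\theta$-psh $u$, then $\osc\psi\le C(m,A)/a$.}

\medskip\noindent{\bf Theorem B} (Cheng--Yau \cite[\S4]{CY2}). {\em Let $\theta$ be a complete K\"ahler form of bounded geometry in dimension $m$, let $g$ be bounded with all its covariant derivatives, and let $\lambda>0$. Then $(\theta+\ddc v)^m=e^{\lambda v+g}\theta^m$ has a bounded smooth solution for which $\theta+\ddc v$ is uniformly equivalent to $\theta$.}

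\medskip\noindent{\bf Theorem C} (Ohsawa--Takegoshi extension, see \cite{De}). {\em Let $Z$ be a $k$-dimensional projective submanifold, $u$ a smooth $\omega_\FS$-psh function on $Z$, and $x\in Z$. There is a section $\varsigma$ of $K_Z(2k+1)$ with $\varsigma(x)\neq0$ and $\int_Z|\varsigma|^2e^{-u}\omega_\FS^k\le C(k)|\varsigma(x)|^2e^{-u(x)}$, all norms being those of Fubini--Study.}

\medskip
This is extension from the pole of the $k\omega_\FS$-psh function $k\log(|z\wedge x|^2/|z|^2|x|^2)$.

\medskip\noindent{\bf Theorem D} (see \cite{CY1,LY,Li,NST}). {\em On a complete manifold with $\Ric\ge-\lambda$, $0\le\lambda\le1$, let $P_t=e^{t\Delta}$ have kernel $p_t$, and let $0<t\le1/\lambda$. With constants depending only on the dimension:
\begin{enumerate}
\item[(i)] $p_t(y,\cdot)$ is a probability density bounded by $C/\vol B(y,\sqrt t)$.
\item[(ii)] If $u$ is continuous and bounded above, and $\Delta u\ge-c$ weakly with $c\ge 0$, then $u\le P_tu+ct$.
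\item[(iii)] If $u\ge0$ is bounded and subharmonic, then $\sup_{B(y,\sqrt t)}u\le CP_tu(y)$.
\item[(iv)] If $u$ is harmonic, then $|du|(y)\le C\sup_{B(y,1)}|u|$.
\item[(v)] If $\lambda=0$, the manifold is noncompact and $u$ is subharmonic, then $r^2\mean_{B(y,r)}\Delta u\le C\big(\mean_{B(y,10r)}u_++|u(y)|\big)$.
\end{enumerate}}

Here (iii) follows from (ii) and the parabolic Harnack inequality. Statement (v) combines the mean value inequality with the lower bound for the Green function of $B(y,5r)$.

\section{The semiflat metric}

This section does not use condition (ii). Its purpose is to show that the semiflat metric has a potential with logarithmic singularities, and that an arbitrary K\"ahler potential obeys a logarithmic bound in an integral sense.

\subsection{Potentials on the base}

\begin{lemma}\label{base}
There are continuous psh functions $\Gamma_\FS$, $\Gamma$ and $F$ on $\C^k$ with
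\[
\ddc\Gamma_\FS=\pi_*\omega_\FS^{k+1},\qquad\ddc\Gamma=\beta_{\omega_0},\qquad\ddc F=\beta\le e^{CT}\ddc\Gamma_\FS .
\]
Moreover $|\Gamma|\le CT$, and for some $c>0$,
\[
|\Gamma_\FS(b)-\Gamma_\FS(b')|\le e^{CT(b)}|b-b'|^c\quad\text{if }|b-b'|\le1.
\]
\end{lemma}

\begin{proof}
The map $\pi$ is flat over $\C^k$, so the Chow forms of its fibres are given by a nowhere vanishing polynomial map $b\mapsto\mathrm{Ch}_b$. By Crofton's formula we may take for $\Gamma_\FS$ a multiple of $I(\mathrm{Ch}_b)$, where
\[
I(q)=\int\log|q(H_0,\dots,H_k)|^2\,dH
\]
and the $H_i$ range over linear forms of unit length. The function $I(q)-\log\|q\|^2$ is homogeneous of degree zero. It is H\"older continuous on the unit sphere, since
\[
\big|\log|q|-\log|q'|\big|\le C|q-q'|^c(|q|^{-c}+|q'|^{-c})
\]
and the integrals of $|q|^{-c}$ are uniformly bounded for small $c$. As $e^{-CT}\le\|\mathrm{Ch}_b\|\le e^{CT}$, we obtain the H\"older estimate and $|\Gamma_\FS|\le CT$.

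The currents $\beta_{\omega_0}$ and $C\ddc\Gamma_\FS-\beta_{\omega_0}$ are positive and extend to $\PP^k$. So they have psh potentials $\Gamma$ and $\Gamma'$ bounded above by multiples of $T$. By Liouville's theorem $\Gamma+\Gamma'-C\Gamma_\FS$ is constant. This gives the lower bound for $\Gamma$. It also gives continuity, since two upper semicontinuous functions with continuous sum are continuous. The bound for $\beta$ follows from \eqref{alg}, and it implies in the same way that any psh potential $F$ is continuous.
\end{proof}

In particular $\beta$ puts no mass on $\{s=0\}$, so by \S\ref{sk} condition (ii) is independent of $\kappa$. By \eqref{cometric}, $F$ is strictly psh. Richberg's theorem provides a smooth psh function $F_1$ on $\C^k$ with $|F_1-F|\le1$, which we fix.

\subsection{Plurisubharmonic functions on the fibres}

\begin{lemma}\label{skoda}
There are $\alpha_1,C>0$ such that, for every $b\in B^\circ$ and every $\omega_0$-psh function $u$ on $M_b$,
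\[
\int_{M_b}e^{\alpha_1(\sup u-u)}\,dm_b\le e^{CL(b)}.
\]
The same holds with $\omega_0^k/V$ in place of $m_b$.
\end{lemma}

\begin{proof}
The measures $m_b$, $\omega_0^k$ and $\omega_\FS^k$ are interchangeable here. By regularization we may assume that $u$ is smooth, with $\sup u=0$. Apply Theorem C at a maximum point of $u$, and normalize the section by $\max|\varsigma|=1$. Then $\int|\varsigma|^2e^{-u}\omega_\FS^k\le C$. By H\"older's inequality it suffices to prove
\begin{equation}\label{neg}
\int_{M_b}|\varsigma|^{-2\epsilon}\,\omega_\FS^k\le e^{CL(b)}
\end{equation}
for some fixed $\epsilon>0$.

By Kodaira vanishing, the spaces $H^0(M_b,K_{M_b}(2k+1))$ form an algebraic vector bundle. Hence the triples $(b,\varsigma,y)$ with $\max|\varsigma|=1$ and $y\in M_b$ form a semialgebraic set which is proper over $B^\circ$. The vanishing order of $\varsigma$ at $y$ is at most the degree $m$ of its divisor, a fixed number.

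The algebraic bounds now give the following. Near $y$, the fibre is a graph of bounded slope over a ball of radius $e^{-CL}$ in its tangent space. In this chart $\varsigma$ is a bounded holomorphic function whose $m$-jet at the centre has norm at least $e^{-CL}$.

Shrink the radius to $\varrho=e^{-C'L}$. The Taylor polynomial of degree $m$ then has supremum at least $ce^{-CL}\varrho^m$, while the remainder is at most $C(e^{CL}\varrho)^{m+1}$, which is much smaller if $C'$ is large. After rescaling the ball and dividing by the supremum, $\varsigma$ therefore lies in a fixed compact family of nonzero holomorphic functions. For such a family the integrals of $|\varsigma|^{-2\epsilon}$ over the half ball are uniformly bounded if $\epsilon$ is small. Covering $M_b$ by $e^{C''L}$ half balls proves \eqref{neg}.
\end{proof}

Let $\omega=\omega_0+\ddc\varphi$ be defined over an open subset of $\C^k$ and positive on the smooth fibres. The fibrewise Aubin--Yau energy
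\[
e_\varphi(b)=\frac1{(k+1)V}\sum_{j=0}^k\int_{M_b}\varphi\;\omega^j\wedge\omega_0^{k-j},\qquad b\in B^\circ,
\]
is the mean of $\varphi$ for a probability measure on $M_b$, and
\begin{equation}\label{energy}
\ddc(e_\varphi+\Gamma)=\frac{\pi_*\omega^{k+1}}{(k+1)V}.
\end{equation}
If $\omega$ is K\"ahler, then $E=e_\varphi+\Gamma$ is psh and locally bounded, so it extends as a psh function across $\{s=0\}$. We set
\[
U=E-\varphi,\qquad\text{so that}\qquad\Delta U\ge\tr_\omega\omega_0-n .
\]
Adding to $\varphi$ a pluriharmonic function on the base does not change $U$.

\begin{corollary}\label{U}
There are constants $\alpha_2,C>0$, independent of the K\"ahler form $\omega$ and of its domain, such that
\begin{gather}
\int e^{\alpha_2U_+-CT}\,\mu\le C,\label{expU}\\
\sup_{M_b}(-U)\le k\sup_{M_b}U+CL(b),\qquad b\in B^\circ.\label{twosided}
\end{gather}
\end{corollary}

\begin{proof}
We have $U\le\sup_{M_b}\varphi-\varphi+CT$. By Lemma~\ref{skoda} and Jensen's inequality, $\int e^{\alpha_2U_+}dm_b\le e^{\alpha L}$ if $\alpha_2$ is small. Now \eqref{expU} follows from \eqref{alg} and the choice of $\alpha$.

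The $k+1$ integrals of $\varphi-e_\varphi$ against $\omega^j\wedge\omega_0^{k-j}/V$ add up to zero. So the one with $j=0$ is at most $k\sup_{M_b}(e_\varphi-\varphi)$. By Lemma~\ref{skoda}, $\sup_{M_b}\varphi$ exceeds the $\omega_0^k$-mean of $\varphi$ by at most $CL$. This gives \eqref{twosided}.
\end{proof}

\subsection{The semiflat potential}

\begin{proposition}\label{sf}
There are a constant $C_0>0$ and a smooth function $\rho$ on $M^\circ$ with $|\rho|\le\frac12C_0L$, such that $\omega_V=\omega_0+\ddc\rho$ is semipositive of rank $k$ and restricts to $\omega_b$ on each fibre. The semiflat metric $\omega_\sfl=\omega_V+\beta$ is compatible with $\Omega$.
\end{proposition}

\begin{proof}
Define $\rho_1$ by $(\omega_0+\ddc\rho_1)|_{M_b}=\omega_b$ and $e_{\rho_1}=0$. By Lemma~\ref{skoda} and Jensen's inequality, the last part of Theorem A applies to $\nu=m_b$ with $a=\alpha_1/L(b)$ and $A=e^C$. Hence $|\rho_1|\le CL$.

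Over a ball in $B^\circ$, the real torus $H_1(M_b,\R)/H_1(M_b,\mathbb Z)$ acts by holomorphic fibrewise translations which preserve $\Omega$. Let $\bar\omega_0$ be the average of $\omega_0$ under this action. Then $\omega_0-\bar\omega_0=d\eta$ for a real form $\eta$ of average zero. The form $\eta^{0,1}$ is $\bar\partial$-closed and its Dolbeault class vanishes on every fibre. Since the ball is Stein, it is $\bar\partial$-exact. Thus $\omega_0-\bar\omega_0$ is $\ddc$-exact, and $\omega_0+\ddc\rho_1$ differs from $\bar\omega_0$ by $\ddc$ of a function on the base.

It follows that $\omega_0+\ddc\rho_1$ is translation invariant. Splitting the tangent bundle into the vertical part and its orthogonal complement, we write this form as an invariant semipositive form $\omega_V$ of rank $k$ plus a form on the base. By \eqref{energy}, the latter is $\ddc\Gamma$. So we may take $\rho=\rho_1-\Gamma$.

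The restriction of $\Omega$ to $\ker\omega_V$ is invariant, hence it is the pullback of $V^{-1}\pi_*(\Omega\wedge\omega_V^k)$. This equals $\tau=0$, because forms of type $(k+1,k-1)$ have zero fibre integral. Consequently, if $e_1,\dots,e_k$ is a $\beta$-unitary coframe on the base, then $\Omega=\sum e_j\wedge e_{k+j}$ with each $e_{k+j}$ vanishing on $\ker\omega_V$. By \eqref{hodge}, the $e_{k+j}$ are unitary for $\omega_b$. This proves compatibility.
\end{proof}

\section{Approximate solutions}

From now until \S\ref{converse} we assume condition (ii). Thus $F-G$ is psh. After adding a constant we have $G\ge T$, and for every $\delta>0$,
\begin{equation}\label{GT}
T\le\delta G+C_\delta .
\end{equation}
Constants $C$ will be independent of $\delta$.

\begin{proposition}\label{approx}
For every small $\delta>0$ there are $\lambda\in(0,\delta]$, a polydisc $\DD\supset\{G\le1/\lambda\}$, and a complete K\"ahler form $\omega=\omega_0+\ddc\varphi$ on $D=\pi^{-1}(\DD)$, with the following properties.
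\begin{enumerate}
\item[(a)] $\omega^n/n!=e^w\mu$ with $w=\lambda(\varphi-F_1)$. In particular $\Ric\omega\ge-\lambda\omega$.
\item[(b)] $\varphi-F\ge-\delta G-C\delta/\lambda$ on $D$, and $T+|\varphi-F|\le C\delta/\lambda$ on $\{G\le1/\lambda\}$.
\item[(c)] $\sup_{\{G\le1/\lambda\}}|\sigma_j-1|\to0$ as $\delta\to0$, for each $j$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. Finitely many constants $C_\delta$ occur in it, none of which depends on $\lambda$ or $\DD$. We choose $\lambda$ so that all of them are at most $\delta/\lambda$. We then take $\DD$ sufficiently large.

\subsection{The equation}
For each nonempty $I\subset\{1,\dots,k\}$, the critical values of $(b_i)_{i\in I}\colon M\to\C^I$ lie in the zero set of a nonzero polynomial. Let $m\ge 2$ exceed the degrees of these polynomials, and put
\[
R_j=R^{m^j},\qquad\DD=\{|b_j|<R_j\text{ for all }j\},\qquad p=-\frac2\lambda\sum_j\log\Big(1-\frac{|b_j|^2}{R_j^2}\Big).
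\]
For large $R$, each of the polynomials has a dominant monomial on the torus $\{|b_i|=R_i,\ i\in I\}$, so it does not vanish there. Therefore, near any point of $\partial D$, the functions $b_i$ with $|b_i|=R_i$ are part of a coordinate system on $M$.

In these coordinates, $\theta=\omega_0+\ddc p$ is the sum of a smooth K\"ahler form and of Poincar\'e metrics in the variables $b_i$. So $\theta$ is complete with bounded geometry, and $\theta^n/(e^{\lambda p}\mu)$ is smooth and positive on $\bar D$. Theorem B gives a complete solution of the equation in (a), with $\varphi-p$ bounded and $\omega$ equivalent to $\theta$. Its Ricci form is
\[
-\ddc w=-\lambda\omega+\lambda(\omega_0+\ddc F_1)\ge-\lambda\omega.
\]
We also take $R$ so large that the closed unit neighbourhood of the compact set $\{G\le1/\lambda\}$ lies in $\DD$, with $p\le1$ on it.

\subsection{The upper bound}
On $D\cap M^\circ$ consider
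\[
\varphi^+=F+\rho-C_0\log|s|^2+\delta G+2p .
\]
Since $\rho-C_0\log|s|^2\ge\frac12C_0L-CT$, the function $\varphi-\varphi^+$ tends to $-\infty$ at $\{s=0\}$ and at $\partial D$. At its maximum point,
\[
\omega\le\omega_V+(1+\delta)\beta+2\ddc p .
\]
The determinant of a positive matrix plus a nonnegative diagonal matrix is affine in each diagonal entry, with nonnegative coefficients. So we can extract the factor $\prod(1-|b_j|^2/R_j^2)^{-2}=e^{\lambda p}$, and \eqref{cometric} gives
\[
e^{\lambda(\varphi-F_1)}\le e^{\lambda p}\Big(1+\delta+\frac{e^{CT}}{\lambda R^2}\Big)^k
\]
at that point. Because $G/T\to\infty$ and $G\ge1$, we can take $R$ so large that
\[
\frac k\lambda\log\Big(1+\frac{e^{CT}}{\lambda R^2}\Big)\le\frac\delta2\,G\quad\text{on all of }\C^k.
\]
Then $\varphi-F\le1+p+k\delta/\lambda+\frac\delta2G$ at the maximum point, and \eqref{GT} yields $\max(\varphi-\varphi^+)\le k\delta/\lambda+C_\delta$. Hence
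\begin{equation}\label{pole}
\varphi-F-\delta G\le2p+CL+C\delta/\lambda\quad\text{on }D .
\end{equation}

It remains to remove the pole of $L$. Let $G(y)\le1/\lambda$ and $b=\pi(y)$. By Lemma~\ref{base}, the function
\[
\varphi-F-\delta G+e^{CT(b)}\Gamma_\FS
\]
is $\omega_0$-psh over the unit ball about $b$, for suitable $C$. Apply the sub-mean value inequality on the coordinate ball of radius $e^{-C'T(b)}$ about $y$. If $C'$ is large, the last term oscillates by at most $1$ there, again by Lemma~\ref{base}. From \eqref{pole} and \eqref{meanL} we get $\varphi-F-\delta G\le CT+C\delta/\lambda$ at $y$. With \eqref{GT}, this gives the upper bounds in (b).

\subsection{The lower bound}
We cut off the semiflat potential very close to the singular fibres, and make up for the lost volume by a bounded perturbation. For a large constant $C_1$, put
\[
u=\max\big\{\rho+C_0\log|s|^2+C_1T,\ \ C_1\log\delta\big\}.
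\]
This function is continuous on $M$, and $-C_\delta\le u\le CT$. Let $K\subset\bar D$ be the compact set on which $u=C_1\log\delta$. On $K$ we have $\frac32C_0L\ge C_1(T+|\log\delta|)$.

Apply Theorem A on $X$ to the normalized densities proportional to $(e^{-L}+1/j)^{-\alpha}$, which are bounded in $L^2$. We obtain uniformly bounded $\psi_j$ with
\[
(\omega_0+\ddc\psi_j)^n\ge c\,(e^{-L}+1/j)^{-\alpha}\omega_0^n .
\]
By \eqref{alg} we can fix $C_1$, independently of $\delta$, so that $c\delta^ne^{\alpha L}\omega_0^n/n!\ge2e^T\mu$ on $K$. Then $\psi=\psi_j$ satisfies $\delta^n(\omega_0+\ddc\psi)^n/n!\ge e^T\mu$ on $K$ if $j$ is large. Define
\[
\varphi^-=F+(1-2\delta)u+\delta\psi-\delta G .
\]
By \eqref{GT},
\begin{equation}\label{sub}
-\delta G-C_\delta\le\varphi^--F\le C_\delta .
\end{equation}

\begin{lemma}\label{touch}
Suppose that $v$ is smooth and $\varphi^--v$ has a local maximum at $x\in D$. Then $\chi=\omega_0+\ddc v$ satisfies one of the following at $x$:
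\begin{enumerate}
\item[(1)] $x\in M^\circ$ and $\chi\ge(1-2\delta)\omega_\sfl$;
\item[(2)] $\chi\ge\frac12\omega_0$ and $\chi^n/n!\ge e^T\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\notin K$, then near $x$ the function $\varphi^-$ is the sum of $(1-2\delta)(F+\rho)+\delta\psi$ and a psh function. This gives (1). If $x\in K$, replacing $u$ by the constant $C_1\log\delta$ preserves the local maximum. As $F-\delta G$ is psh, we get $\chi\ge(1-\delta)\omega_0+\delta(\omega_0+\ddc\psi)$, which gives (2).
\end{proof}

Since $\varphi\to+\infty$ at $\partial D$, the function $\varphi^--\varphi$ attains its maximum. There Lemma~\ref{touch} gives $e^w\ge(1-2\delta)^n$, and so $\varphi-F\ge-C\delta/\lambda$. By \eqref{sub},
\begin{equation}\label{lower}
\varphi^--\varphi\le C\delta/\lambda\quad\text{on }D.
\end{equation}
Together with \eqref{sub}, this completes the proof of (b).

\subsection{The norm of the symplectic form}
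The Bochner formula gives $\Delta\log|\Omega|^2_\omega\ge-2\lambda$. The function
\[
H=\log|\Omega|^2_\omega+\frac\lambda{\sqrt\delta}(\varphi^--\varphi)
\]
tends to $-\infty$ at $\partial D$, since $|\Omega|_\omega$ is bounded. By \eqref{sub} and \eqref{lower},
\begin{equation}\label{H}
H\le\log|\Omega|^2_\omega+C\sqrt\delta-\frac{w_+}{\sqrt\delta}.
\end{equation}
At a maximum point of $H$, apply Lemma~\ref{touch} to $v=\varphi-\lambda^{-1}\sqrt\delta\log|\Omega|^2_\omega$. For this choice $\tr_\omega\chi\le n+2\sqrt\delta$.

In case (2) we have $\omega_0\le C\omega$, so $|\Omega|^2_\omega\le e^{CT}$. The inequality of arithmetic and geometric means gives $e^{T-w}\le e^{2\sqrt\delta}$, so $w\ge T/2$. By \eqref{H}, $\max H\le0$ for small $\delta$.

In case (1), let $\nu_1,\dots,\nu_n$ be the eigenvalues of $\omega_\sfl$ with respect to $\omega$. Since $\omega_\sfl$ is compatible with $\Omega$,
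\[
\sum\nu_j\le n+C\sqrt\delta,\qquad\prod\nu_j=e^{-w},\qquad|\Omega|^2_\omega\le k\max\nu_j^2\le C.
\]
If $w\ge\delta^{1/4}$, then \eqref{H} again gives $\max H\le0$. Otherwise the first two relations force $\nu_j=1+o(1)$ as $\delta\to0$, and then $\max H\le\log k+o(1)$.

So in all cases $H\le\log k+o(1)$ on $D$. On $\{G\le1/\lambda\}$, property (b) and \eqref{sub} give $|w|+\lambda|\varphi^--\varphi|\le C\delta$. By \eqref{sigma},
\[
\sum\sigma_j^2\le k+o(1)\qquad\text{and}\qquad\prod\sigma_j^2=1+o(1)
\]
uniformly on this set. This proves (c), and with it Proposition~\ref{approx}.\qed

\section{A priori estimates}

The bound $\delta/\lambda$ for the potential tends in general to infinity. We now derive estimates which are uniform in $\delta$. Balls, volumes and the heat semigroup refer to the metric $\omega$ of Proposition~\ref{approx}, and $E$ and $U$ are the associated functions.

Put $D'=\{G<1/\lambda\}$. For small $\delta$, property (c) and Lemma~\ref{fibre} show that $2E-F$ and $2F-E$ are psh on $D'\cap M^\circ$. Being locally bounded, they extend as psh functions to $D'$. In particular, $E$ and $U$ are continuous on $D'$.

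\subsection{The heat kernel inequality}
Define $v(y)=\log_+\big(1/\vol B(y,1)\big)$.

\begin{proposition}\label{heat}
For $y\in D'$ and $1\le t\le1/\lambda$,
\[
2U(y)+\tfrac18P_tG(y)\le G(y)+C\big(t+v(y)\big).
\]
\end{proposition}

\begin{proof}
Consider
\[
W_1=2U-G=(2E-F)+(F-G)-2\varphi,\qquad W_2=F-\tfrac12G-\varphi-\tfrac1{4\lambda}.
\]
Since $\Delta\varphi\le n$, we have $\Delta W_1\ge-2n$ on $D'$ and $\Delta W_2\ge-n$ on $D$. By (b), $|U|\le C\delta/\lambda$ on $D'$. Hence on the part of $D'$ where $G\ge\frac3{4\lambda}$,
\[
W_2-W_1\ge\frac G2-\frac1{4\lambda}-\frac{C\delta}\lambda>0 .
\]
The function $W$ which equals $\max(W_1,W_2)$ on $D'$ and $W_2$ elsewhere is therefore continuous, with $\Delta W\ge-2n$ on $D$.

Again by (b), $W_2\le-G/4$ on $D$, so $W\le2U_+1_{D'}-G/4$. In particular $W$ is bounded above, and Theorem D(ii) gives
\begin{equation}\label{mart}
2U(y)-G(y)\le W(y)\le2P_t(U_+1_{D'})(y)-\tfrac14P_tG(y)+2nt .
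\end{equation}
All terms are finite, because $G$ is bounded on $D$.

On $D'$ the Riemannian measure is at most $2\mu$, and $p_t(y,\cdot)\le Ce^{v(y)}$. Apply Jensen's inequality to $(\alpha_2U_+-CT)1_{D'}$ and the heat kernel measure. By \eqref{expU} we obtain
\[
\alpha_2P_t(U_+1_{D'})(y)\le CP_tT(y)+\log\big(1+Ce^{v(y)}\big).
\]
Insert this into \eqref{mart}. By \eqref{GT}, any fixed multiple of $P_tT$ is at most $\frac18P_tG+C$, and the result follows.
\end{proof}

\subsection{Noncollapsing}
Proposition~\ref{heat} bounds the potential by $v$. We show that conversely $v$ is bounded by a small multiple of the potential.

\begin{proposition}\label{local}
On each compact subset of $M$ we have $v+|U|\le C$ and $C^{-1}\omega_0\le\omega\le C\omega_0$ for all small $\delta$, with $C$ independent of $\delta$.
\end{proposition}

\begin{proof}
Put $K_r=\{|\pi|\le r\}$ and $v_r=\sup_{K_r}v$. Fix $a\ge1$. Constants may now depend on $a$, and $\delta$ is so small that $K_{a+2}\subset D'$. For $a\le r<r'\le a+1$ set
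\[
h=\tfrac14(r'-r),\qquad\Lambda=1+v_{r'}+|\log h| .
\]

\emph{Step 1. We have $|U|\le C\Lambda$ on $K_{r+3h}$.}

Proposition~\ref{heat} with $t=1$ gives $U\le C\Lambda$ on $K_{r'}$. By \eqref{twosided}, $-U\le C(\Lambda+L)$ there. The function $2F-U=(2F-E)+\varphi$ is $\omega_0$-psh. The sub-mean value inequality on coordinate balls of radius $ch$, together with \eqref{meanL}, gives the claim.

\smallskip
\emph{Step 2. We have $e^{-C\Lambda}\omega_0\le\omega\le e^{C\Lambda}\omega_0$ on $K_{r+2h}$.}

For $y\in K_{r+3h}$, Step 1 and Proposition~\ref{heat} give $P_1T(y)\le P_1G(y)\le C\Lambda$. As $T$ is psh, Theorem D(iii) shows that $T\le C\Lambda$ on $B(y,1)$. By Theorem D(iv), $|db_j|_\omega\le e^{C\Lambda}$ at $y$. So $\zeta=(r+3h)^2-|b|^2$ satisfies $|\partial\zeta|^2+|\Delta\zeta|\le e^{C\Lambda}$ on $K_{r+3h}$.

Let $q=\tr_\omega\omega_0$. The Chern--Lu inequality gives $\Delta\log q\ge-\lambda-Aq$, where $A$ depends only on the curvature of $\omega_0$. Recall that $U=E-\varphi$ with $E$ psh. At a maximum point of $\log q+(A+1)U+2\log\zeta$ on $K_{r+3h}$ we thus have
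\[
0\ge q-C-e^{C\Lambda}\zeta^{-2}.
\]
With Step 1 this gives $\zeta^2q\le e^{C\Lambda}$ throughout $K_{r+3h}$, which is the lower bound for $\omega$. The upper bound follows, since $\omega^n$ is uniformly comparable with $\omega_0^n$ on $K_{a+2}$.

\smallskip
\emph{Step 3. We have $v_r\le\frac12v_{r'}+C(1+|\log h|)$.}

Let $y\in K_r$, and let $Q_\varrho$ be the coordinate ball of radius $\varrho$ about $y$. For $\varrho\le ch$ we have $Q_{2\varrho}\subset K_{r+2h}$. On this set, $\omega=\omega_0+\ddc\varphi$ with $|\varphi|\le C\delta/\lambda$, and also $\omega\le\omega_0+\ddc(2F-U)$ with $|2F-U|\le C\Lambda$. Integration against a cutoff function gives
\[
\varrho^2\mean_{Q_\varrho}\tr_{\omega_0}\omega\le C\Theta,\qquad\Theta=\min(\Lambda,\delta/\lambda)\ge1,
\]
where the mean is taken for Lebesgue measure.

The $\omega$-distance $f$ from $y$ satisfies $|df|^2_{\omega_0}\le C\tr_{\omega_0}\omega$. By the Euclidean Poincar\'e inequality, its means over $Q_\varrho$ and $Q_{\varrho/2}$ differ by at most $C\sqrt\Theta$. By Step 2, $f\le1$ on $Q_\varrho$ for $\varrho=e^{-C'\Lambda}$. Summing over the at most $C\Lambda$ intermediate dyadic radii gives $\mean_{Q_{ch}}f\le C\Lambda\sqrt\Theta$.

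Consequently a ball $B(y,\ell)$ of radius $\ell=C\Lambda\sqrt\Theta$ contains half of $Q_{ch}$, and has volume at least $c'h^{2n}$. Note that $\ell\le C\Lambda^{3/2}$ and $\sqrt\lambda\,\ell\le C\sqrt\delta\,\Lambda$. The Bishop--Gromov inequality now yields
\[
v(y)\le C\big(1+\log\ell+\sqrt\lambda\,\ell+|\log h|\big)\le C\big(1+\log\Lambda+\sqrt\delta\,\Lambda+|\log h|\big).
\]
For small $\delta$ this is at most $\frac12\Lambda+C(1+|\log h|)$, as claimed.

\smallskip
Finally, take $r_j=a+1-2^{-j}$. Step 3 gives $v_{r_j}\le\frac12v_{r_{j+1}}+C(j+1)$. Since $v_{a+1}$ is finite for each $\delta$, iteration gives $v_a\le C$. As $a$ was arbitrary, the remaining assertions follow from Steps 1 and 2.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Passing to the limit}
We first prove that (ii) implies (i). By Propositions~\ref{approx} and \ref{local}, both $w$ and $\ddc w=\lambda(\omega-\omega_0-\ddc F_1)$ are locally uniformly bounded. So $w$ is locally bounded in $C^1$. The Evans--Krylov estimate for H\"older data \cite{Wa}, applied to local potentials, bounds $\omega$ in a H\"older norm. Schauder estimates for the two equations then bound all derivatives of $w$ and $\omega$.

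Along a sequence $\delta\to0$ we thus obtain a smooth limit on $M$ in the class $\kappa$. By (c) all its $\sigma_j$ equal $1$, so it is compatible with $\Omega$.

Fix $y\in M$. For $1\le r\le\lambda^{-1/2}$, Propositions~\ref{heat} and \ref{local} give $P_{r^2}G(y)\le Cr^2$. By \eqref{GT} and Theorem D(iii), for every $\epsilon>0$,
\begin{equation}\label{growth}
\sup_{B(y,r)}T\le\epsilon r^2+C_\epsilon ,
\end{equation}
with $C_\epsilon$ independent of $\delta$ and $r$. A path of length less than $r$ for the limit has length less than $r$ for the approximating metrics once $\delta$ is small. So \eqref{growth} holds for the limit and all $r\ge1$. Since $T$ is proper on $M$, the limit is complete and of moderate growth.

From now on $\omega$ denotes the limit. We prove \eqref{asym}. After passing to a subsequence, the locally bounded $\omega_0$-psh functions $2F-U$ converge in $L^1_{\mathrm{loc}}$ and almost everywhere. By (c) and Lemma~\ref{fibre}, $\ddc E\to\beta$. The limit function $U$ therefore satisfies $\omega=\omega_0+\beta-\ddc U$, and it obeys \eqref{expU} by Fatou's lemma.

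Put $\Psi=U+\rho+C_0\log|s|^2$. On $M^\circ$ we have $\Delta\Psi=\tr_\omega\omega_\sfl-n\ge0$. As $\Psi\to-\infty$ along $\{s=0\}$, it is subharmonic on $M$. Moreover $\Psi\le U_++CT$. By Jensen's inequality, \eqref{expU} and \eqref{growth},
\[
\mean_{B(y,r)}\Psi_+\le C\sup_{B(y,r)}T+C=o(r^2).
\]
Theorem D(v) gives \eqref{asym} for $y\in M^\circ$, and volume doubling extends it to every centre.

\subsection{The converse}\label{converse}
Let $\omega$ be as in (i), and let $f$ be the squared distance from a point $y$. We claim that a positive multiple of
\[
G=\pi_*(f\omega^k)
\]
satisfies (ii). This function is continuous \cite[\S3.3]{Ki}, and $G/T\to\infty$ by moderate growth. It remains to show that $\ddc G\le C\beta$.

For a hyperk\"ahler metric and real tangent vectors $\xi,\eta$, the Bianchi identity gives
\[
\mathrm{Rm}(\xi,\eta,\eta,\xi)+\mathrm{Rm}(I\xi,\eta,\eta,I\xi)=\mathrm{Rm}(\xi,I\xi,I\eta,\eta).
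\]
The right side changes sign when $\xi$ is replaced by $J\xi$. So $\mathrm{Rm}(\cdot,\eta,\eta,\cdot)$ has trace zero on every quaternionic line.

Let $c\colon[0,1]\to M$ be a minimizing geodesic from $y$ to $x$. Extend $\xi\in T_xM$ by parallel transport. The energy of the path $\exp_{c(t)}(t\xi)$ is a smooth upper support function for $f\circ\exp_x$ at $\xi=0$, with Hessian
\[
2|\xi|^2-2\int_0^1t^2\,\mathrm{Rm}(\xi,\dot c,\dot c,\xi)\,dt .
\]
Its trace on each quaternionic line is $8$. The function $f$ is locally semiconcave, so the singular part of its distributional Hessian is nonpositive. Hence the trace of $\nabla^2f$ along any smooth field of quaternionic lines is at most $8$ as a measure.

Now consider the closed form
\[
\Xi=\frac{\omega^k}{k!}-\Omega\wedge\bar\Omega\wedge\frac{\omega^{k-2}}{(k-2)!},
\]
where the second term is omitted if $k=1$. Since the fibres are Lagrangian, $G=k!\,\pi_*(f\Xi)$. Given $0\ne v\in T_bB^\circ$ and a point of $M_b$, choose a unitary coframe with $\Omega=\sum e_j\wedge e_{k+j}$, such that $e_1,\dots,e_k$ vanish on the fibre and $e_2,\dots,e_k$ vanish on $v^\perp$. On the space $\C v^\perp\oplus TM_b$ the form $\Omega$ restricts to $e_1\wedge e_{k+1}$, and so
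\[
\ddc f\wedge\Xi=\big(f_{1\bar1}+f_{k+1,\overline{k+1}}\big)\frac{\omega^{k+1}}{(k+1)!}
\]
on this space. The bracket is a fixed positive multiple of the trace of $\nabla^2f$ on the quaternionic line through $v^\perp$.

Integrating over the fibres and using Lemma~\ref{fibre}, we get $\ddc G\le C\beta_\omega=C\beta$ on $B^\circ$. The continuous function $CF-G$ is thus psh off an analytic set, hence psh. This completes the proof of Theorem~\ref{main}.\qed

\subsection{Spectral curves}

\begin{proof}[Proof of Theorem~\ref{spectral}]
Let $\Omega_S$ be the symplectic form on $S\setminus Y$ with polar divisor $Y$. The normal bundle of $\Sigma$ is $K_\Sigma$ and $H^1(\mathcal O_S)=0$, so $|\Sigma|$ has dimension $k$. Let $P_0$ define $\Sigma$. For any section $P$ of $\mathcal O(\Sigma)$, the function $P/P_0$ is constant on the support of $Y$. The members of $|\Sigma|$ disjoint from $Y$ are therefore the curves
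\[
\Sigma_b=\Big\{P_0+\sum b_jP_j=0\Big\},\qquad b\in\C^k,
\]
where the functions $f_j=P_j/P_0$ are linearly independent and vanish on the support of $Y$.

We recall why the support map $\pi\colon M\to\C^k$ is an integrable system. It is projective, and its general fibre is a component of $\operatorname{Pic}(\Sigma_b)$. For a stable sheaf $\mathcal E$ in $M$, Serre duality and Riemann--Roch give $\dim\operatorname{Ext}^1(\mathcal E,\mathcal E)=\Sigma^2+2=2k$, so $M$ is smooth. It carries a symplectic form $\Omega$ for which the general fibre is Lagrangian \cite{Mu,Bo}, \cite[\S8]{DM}, and $\pi$ is equidimensional by \cite{Ma}.

Under the Abel--Jacobi map, $a_v$ corresponds, up to a constant, to the contraction of $\Omega_S$ with the normal field of $\Sigma_b$ determined by $v$ \cite[\S8]{DM}. Compare $\kappa$ with the theta polarization as in \S\ref{sk}. It follows that, over the locus of smooth curves, $\beta$ is uniformly equivalent to the fibre integral of $\Omega_S\wedge\bar\Omega_S$ over the universal curve. By Fubini's theorem, this fibre integral is
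\[
\beta_S=\int_{x\in S\setminus Y}[H_x]\;\Omega_S\wedge\bar\Omega_S,\qquad H_x=\{b:x\in\Sigma_b\}.
\]

Choose a closed coordinate bidisc $\{|z|,|z'|\le1\}$ disjoint from $\Sigma$, in which the support of $Y$ is $\{z=0\}$. For $0<t\le1$, put
\[
g_t(b)=\mean_{|z|=t,\ |z'|\le1}\ \log\Big|1+\sum b_jf_j(z,z')\Big|^2 .
\]
This function is psh in $b$ and continuous in $(t,b)$. It is nonnegative, because the integrand is subharmonic in $z$ and vanishes at $z=0$. It is zero when $t|b|$ is small, because the integrand is then harmonic in $|z|\le t$. Since $1,f_1,\dots,f_k$ are linearly independent, $g_t-T$ is bounded, uniformly for $t$ in compact subsets of $(0,1]$. Hence
\[
G=\int_0^1g_t\,\frac{dt}t
\]
is continuous and psh, and $G\ge|\log t_0|\,T-C(t_0)$ for every $t_0\in(0,1)$. In particular $G/T\to\infty$.

Because $\Omega_S$ has a pole along $Y$, the measure $\Omega_S\wedge\bar\Omega_S$ dominates a multiple of $|z|^{-2}$ times Lebesgue measure on the bidisc. The Poincar\'e--Lelong formula then gives $\ddc G\le C\beta_S\le C'\beta$ over the locus of smooth curves. By continuity of $G$ and $F$, the inequality $\ddc G\le C'\beta$ holds on all of $\C^k$. So $G/C'$ satisfies (ii), and Theorem~\ref{main} applies.
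\end{proof}

\end{document}
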